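\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\OM}{\mathsf{OM}}
\newcommand{\Slow}{\mathsf{Slow}}
\newcommand{\ok}{\mathrm{ok}}

\begin{document}
\title{Byzantine Agreement in $t+1$ Rounds with Optimal Resilience and $O(n\ell+nt)$ Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In Byzantine agreement (BA), $n$ processors, at most $t$ of them dishonest, must decide on a common $\ell$-bit value. An error-free protocol needs $n\ge 3t+1$ processors, $t+1$ rounds and $\Omega(nt)$ bits. Chen's protocol COOL has optimal resilience and uses $O(t)$ rounds and $O(n\ell+nt\log t)$ bits. Later refinements remove the logarithm, but none attains $t+1$ rounds. Even for $\ell=1$, the best bound previously known with optimal resilience and $t+1$ rounds is $\tilde O(n^3)$ bits.

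We present a deterministic, error-free and signature-free protocol, called TOLL, that reaches agreement in $t+1$ rounds with $O(n\ell+nt)$ bits, for every $n\ge 3t+1$ and every $\ell\ge1$. The same bounds hold for Byzantine broadcast. The protocol is a recursion over committees that loses no round between one committee and the next: as long as the honest processors disagree, it discards one dishonest processor for each round spent.
\end{abstract}

\section{Introduction}

The Byzantine agreement (BA) problem of Pease, Shostak and Lamport \cite{PSL,LSP} asks $n$ processors with $\ell$-bit inputs to decide on one value, although up to $t$ of them behave arbitrarily. In Byzantine broadcast (BB), the only input belongs to a leader, who may be dishonest. Protocols are compared by their resilience, their number of rounds, and the number of bits they send. An error-free protocol requires
\[
n\ge 3t+1\ \text{ processors \cite{PSL}},\qquad t+1\ \text{ rounds \cite{FL}},\qquad \Omega(nt)\ \text{ bits \cite{DR}}.
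\]
For long values there are also the bounds $\Omega(n\ell)$ for BB and $\Omega(t\ell)$ for BA \cite{FH}; see Remark~\ref{rk:opt}.

For one-bit values, any two of the three displayed bounds are known to be attainable together. The original protocol \cite{PSL,LSP} has optimal resilience and $t+1$ rounds, at exponential cost. Berman and Garay \cite{BG} made the cost polynomial for $n>4t$, and Garay and Moses \cite{GM} did so for $n>3t$. Kowalski and Most\'efaoui \cite{KM} lowered it to $\tilde O(n^3)$ bits, and Abraham and Dolev \cite{AD} obtained optimal early stopping at polynomial cost. Optimal resilience with $O(nt)$ bits is due to Berman, Garay and Perry \cite{BGP} and to Coan and Welch \cite{CW92}, whose protocol takes $t+o(t)$ rounds. Coan and Welch \cite{CW93} also achieved $t+1$ rounds with $O(nt)$ bits, using on the order of $t\log t$ processors.

For long values, a line of work including \cite{FH,LV,NRSVX} led to Chen's protocol COOL \cite{COOL}. It adds a constant number of rounds and $O(n\ell+nt\log t)$ bits to one binary agreement. Chen later reduced the added rounds to four \cite{Ocior}, and the factor $\log t$ disappears if a code over a small alphabet is used \cite{ACOOL,MW25}. Together with \cite{CW92}, this gives $t+o(t)$ rounds and $O(n\ell+nt)$ bits.

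\begin{table}[h]
\centering
\caption{Error-free synchronous BA protocols.}\label{tb:comp}
\begin{tabular}{|l|c|c|c|c|}
\hline
Protocol & input bits & resilience & rounds & communication bits\\ \hline
\cite{GM} & $1$ & $n\ge3t+1$ & $t+1$ & $\mathrm{poly}(n)$\\
\cite{KM} & $1$ & $n\ge3t+1$ & $t+1$ & $\tilde O(n^3)$\\
\cite{CW93} & $1$ & $n=\Omega(t\log t)$ & $t+1$ & $O(nt)$\\
\cite{CW92} & $1$ & $n\ge3t+1$ & $t+o(t)$ & $O(nt)$\\
COOL \cite{COOL} & $\ell$ & $n\ge3t+1$ & $O(t)$ & $O(n\ell+nt\log t)$\\
COOL with \cite{ACOOL,MW25,CW92} & $\ell$ & $n\ge3t+1$ & $t+o(t)$ & $O(n\ell+nt)$\\ \hline
TOLL (this paper) & $\ell$ & $n\ge3t+1$ & $t+1$ & $O(n\ell+nt)$\\ \hline
\end{tabular}
\end{table}

This paper attains all three bounds at once (Table~\ref{tb:comp}). To our knowledge this is new even for $\ell=1$. The protocols of \cite{BGP,CW92,COOL} stop to run a network-wide check before each call to a smaller agreement problem. Our protocol makes the call at once and runs the check alongside it. If the call and the check together leave the honest processors in disagreement, we find a small set that contains one dishonest processor for each round used, and we continue without that set. The name TOLL refers to this charge per round.

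Several ingredients come from earlier work. Recursion over committees is from \cite{BGP,CW92}, and graded decisions go back to \cite{FM}. Composition without overhead rounds, with a separate set of deciding processors, is the theme of \cite{CW93}. Passing a majority bit through disjoint groups is from \cite{BD}. Using a surplus of faults to finish by a background agreement is the cloture idea of \cite{BG,GM}. Discarding small sets that contain a fault is player elimination \cite{HMP}, and separate thresholds for validity and consistency are studied in \cite{FHHW}. Our graded consensus for long values is the matching and dissemination procedure of COOL. Our contribution is the audited relay of Section~\ref{sec:toll} and its accounting, which allow a recursion without overhead at $n=3t+1$.

Section~\ref{sec:model} gives the model and Section~\ref{sec:main} the results. Section~\ref{sec:tools} collects tools and explains the difficulty. The protocol is described in Section~\ref{sec:toll} and analyzed in Section~\ref{sec:analysis}. Section~\ref{sec:bb} treats broadcast, and Section~\ref{sec:concl} concludes. All constants hidden by $O(\cdot)$ are absolute.

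\section{System models}\label{sec:model}

The $n$ processors have known identities and communicate in synchronous rounds over reliable point-to-point channels. A computationally unbounded adversary with full information controls a set $F$ of at most $t$ \emph{dishonest} processors. A missing or malformed message is read as a fixed well-formed one. A processor that sends to a set containing itself also sends to itself. Communication complexity is the worst-case number of bits sent by honest processors.

In BA, each processor $i$ has an input $w_i\in\{0,1\}^\ell$. Every honest processor must produce an output (\emph{termination}), the honest outputs must be equal (\emph{consistency}), and they must equal $w$ if all honest inputs are $w$ (\emph{validity}). In BB, validity requires instead that the output be the leader's input when the leader is honest. A protocol is \emph{error-free} if these conditions hold in every execution.

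For a set $X$ of processors let $f(X)=|F\cap X|$. We call $X$ \emph{sound} if $f(X)<|X|/3$. A local variable is \emph{common} if it has the same value at all honest processors that hold it. Ties and arbitrary choices are resolved by fixed rules.

\section{Main results}\label{sec:main}

\begin{theorem}[BA problem]\label{thm:ba}
For all $t\ge0$, $n\ge3t+1$ and $\ell\ge1$, TOLL is a deterministic, error-free and signature-free BA protocol for $\ell$-bit values that takes $t+1$ rounds and sends $O(n\ell+nt)$ bits.
\end{theorem}

\begin{theorem}[BB problem]\label{thm:bb}
For the same parameters, there is a deterministic, error-free and signature-free BB protocol for $\ell$-bit values that takes $t+1$ rounds, the leader's round included, and sends $O(n\ell+nt)$ bits.
\end{theorem}

Theorem~\ref{thm:ba} is proved in Sections~\ref{sec:toll} and~\ref{sec:analysis}, and Theorem~\ref{thm:bb} in Section~\ref{sec:bb}. The proofs do not depend on any cited result.

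\begin{remark}\label{rk:opt}
Resilience and round complexity are exactly optimal. For $\ell=O(t)$ the communication is optimal up to a constant by \cite{DR}. For larger $\ell$ it matches the bounds of \cite{FH} for BB, and for BA when $n=O(t)$. Those bounds disregard information conveyed by silence; see \cite{MW26}. The constant in our upper bound is enormous, so the theorems concern asymptotics and not practical performance.
\end{remark}

\section{Committees for BA: tools, issues, and challenges}\label{sec:tools}

Throughout this section $N$ is a list of $\nu$ processors, called \emph{members}, and $T=\lfloor(\nu-1)/3\rfloor$. Members are referred to by their positions in $N$.

\subsection{Error correction codes}

\begin{lemma}\label{lm:code}
For all $\nu,\ell\ge1$ there is a code $C:\{0,1\}^\ell\to\Sigma^\nu$, with symbols of $O(1+\ell/\nu)$ bits, in which distinct codewords agree in fewer than $\nu/10$ positions.
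\end{lemma}
\begin{proof}
Use symbols of $\lceil10(1+\ell/\nu)\rceil$ bits. At most $2^\nu|\Sigma|^{0.9\nu}$ words agree with a given word in $\nu/10$ or more positions. Greedy selection therefore yields at least $|\Sigma|^{0.1\nu}2^{-\nu}\ge2^\ell$ codewords.
\end{proof}

To \emph{publish} a string to a processor, member $i$ sends it the $i$th symbol of the encoding of its own copy of the string, and the recipient decodes to a nearest codeword. This takes one round and $O(\nu+\ell)$ bits per recipient. If $N$ is sound and the string is common, the recipient obtains it. In particular, a bit published by a sound $N$ is always the bit of some honest member.

\subsection{Graded consensus}

The next lemma is essentially due to Chen \cite{COOL}; see also the simplified analysis in \cite{AAC}. We include a proof for the codes of Lemma~\ref{lm:code}.

\begin{lemma}\label{lm:gc}
There is a five-round protocol $\GC$ on $\ell$-bit inputs, with messages of $O(1+\ell/\nu)$ bits, that gives each member a value and a grade in $\{0,1\}$. If $N$ is sound, then:
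\begin{enumerate}
\item[(a)] if all honest inputs are $w$, every honest member obtains $w$ with grade $1$;
\item[(b)] if some honest member has grade $1$, the value is common.
\end{enumerate}
In particular, for $\ell=1$ every honest value is an honest input.
\end{lemma}
\begin{proof}
In round 1, member $j$ sends $(C_j(w_j),C_i(w_j))$ to each $i$. Member $i$ \emph{matches} $j$ if this pair equals $(C_j(w_i),C_i(w_i))$. A member reaches stage 1 if it matches at least $\nu-T$ members. It reaches stage $r+1$ if it reached stage $r$ and matches at least $\nu-T$ members that announced stage $r$. Stages 1, 2, 3 are announced in rounds 2, 3, 4. A member has grade $1$ if it receives at least $\nu-T$ announcements of stage 3. In round 5, member $i$ looks for a symbol that at least $T+1$ announcers of stage 3 sent it as coordinate $i$ in round 1. It sends that symbol, or a default symbol if there is none, to all members. Each member decodes the received word to obtain its value. Part (a) is immediate.

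For (b), we first show that the honest members at stage 3 have equal inputs. Let $\eta\ge\nu-T$ be the number of honest members. Any $\nu-T$ members include at least $\eta-T>\eta/2$ honest ones. Let $A(w)$ be the set of honest $j$ with $C_j(w_j)=C_j(w)$. If an honest member with input $w$ reaches stage 1, then $|A(w)|>\eta/2$. For $w\ne w'$ we have $|A(w)\cap A(w')|<\nu/10$. Three different inputs at stage 1 would thus give $\eta>3\eta/2-3\nu/10$, contrary to $\eta>2\nu/3$.

Suppose exactly two inputs $w,w'$ occur at stage 1, named so that at most $\eta/2$ honest members hold $w$. Let $E$ be the set of positions where $C(w)$ and $C(w')$ agree. If an honest holder of $w$ matches an honest holder of $w'$, both lie in $E$. An honest holder of $w$ at stage 2 matches more than $\eta/2$ honest members at stage 1, hence a holder of $w'$, and so it lies in $E$. Consequently, an honest holder of $w$ can match honest members at stage 2 only within $E$. Since $|E|<\eta/2$, it does not reach stage 3.

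Now let an honest member have grade $1$. Then at least $T+1$ honest members reached stage 3, and all honest members at stage 3 have the same input $w$. Every honest $i$ therefore sends $C_i(w)$ in round 5, and every honest member decodes $w$.
\end{proof}

\subsection{Agreement with listeners}

The recursion solves a more general problem than BA. An \emph{instance} consists of a list $N$, a prefix $R$ of $N$ whose members are called \emph{active}, an integer $\tau\ge0$, and a set of \emph{listeners}. Members have $\ell$-bit inputs, and listeners must output after $\tau+1$ rounds. A processor may play both roles. We require:
\begin{itemize}
\item[(V)] If $N$ is sound and all honest inputs are $w$, every honest listener outputs $w$.
\item[(A)] If $N$ is sound and $f(R)\le\tau$, the output is common.
\end{itemize}
With $m=|R|$, the \emph{shape} of the instance is $(\nu,m,\tau)$ and its \emph{slack} is $\sigma=m-3\tau$. Note that (V) may apply when there are more than $\tau$ faults.

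The oral-message protocol of \cite{LSP} adapts to this problem.

\begin{lemma}\label{lm:om}
If $m>3\tau$ and $m>\tau+2T$, there is a protocol satisfying (V) and (A) in which only active members send. For bounded $m$, each of them sends $O(\ell)$ bits to each recipient.
\end{lemma}
\begin{proof}
In $\OM(R,0)$ all of $R$ send their inputs to the listeners. In $\OM(R,\tau)$ with $\tau\ge1$, each $p\in R$ sends its input to $R\setminus\{p\}$, which runs $\OM(R\setminus\{p\},\tau-1)$ on the received values with the same listeners. In both cases a listener obtains one value for each $p\in R$. It outputs their strict majority, or $0^\ell$ if there is none.

We claim that unanimous honest inputs are preserved whenever $|R|>\tau+2f(R)$. The condition is inherited by the sub-instances. By induction, the value obtained for an honest $p$ is its input, and the honest $p$ form a majority. This proves the claim and (V).

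Let $f(R)\le\tau$ and $|R|>3\tau$. The value obtained for an honest $p$ is common, by the claim if $\tau\ge1$. For a dishonest $p$ it is common by induction, since $f(R\setminus\{p\})\le\tau-1$. This proves (A).
\end{proof}

\subsection{Guarded runs}

Let $M_1,\dots,M_r\subseteq N$ be committees with $|M_j|=3\tau_j+1$, and let each member hold a bit. A \emph{guarded run} does the following for $j=1,\dots,r$. The members run $\GC$ on their bits and replace the bits by the values obtained. Then $M_j$ runs an instance of shape $(|M_j|,|M_j|,\tau_j)$ on its bits, with $N$ as listeners. Finally, the members of grade $0$ adopt the output of this instance. The run takes $\sum_j(\tau_j+1)+5r$ rounds.

\begin{lemma}\label{lm:guard}
Let $N$ be sound. Every honest result of a guarded run is an honest input. If some committee is sound and its instance satisfies (V) and (A), the result is common.
\end{lemma}
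\begin{proof}
Once the bit is common, all later grades are $1$ and the bit never changes. This proves the first statement. The output of a sound committee is common by (A). If some honest member has grade $1$ and bit $v$ in that iteration, then all honest members have bit $v$, and the output is $v$ by (V). In either case the bit is common after the iteration.
\end{proof}

\subsection{What goes wrong without the extra rounds?}

An unsound committee $M_j$ contains $\tau_j+1$ dishonest processors, one for each round of its instance. Nothing pays for the rounds of $\GC$, so they must overlap with the committee's work. This raises three issues.

First, the committee starts before $\GC$ ends, and the two may point to different bits. We feed the committee through a relay of constant-size groups and audit the relay afterwards. A mismatch then implies that many dishonest processors lie in an identifiable set of constant size.

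Second, the rounds of the relay must be paid for. The audit accounts for all but the last two. If the relay first becomes unanimous in those two rounds, we need the committee to preserve unanimity against two more faults than usual. This is the purpose of (V), and it requires a slightly oversized committee.

Third, $n=3t+1$ leaves no spare processors for such committees. The relay creates them. Almost all of its rounds are paid for by discarding at most \emph{two} processors that include a dishonest one, whereas the bound $m>3\tau$ allows three.

\section{TOLL: a round-optimal Byzantine agreement protocol}\label{sec:toll}

We use the constants
\begin{gather*}
D=33,\quad h=69,\quad \rho=h^2+h,\quad k=2400,\quad \Delta=\rho+D+5k+3,\\
\Lambda=3\Delta,\quad g=12\Lambda+1,\quad m_0=10^{12},\quad \sigma^*=m_0/10 .
\end{gather*}
A shape $(\nu,m,\tau)$ is \emph{large} if
\[
1\le\sigma\le\sigma^*,\qquad \nu\le1.02\,m,\qquad m\ge m_02^{\sigma^*-\sigma}.
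\]
It is \emph{small} if it is not large and satisfies $\sigma\ge1$, $m>\tau+2T$ and $m<m_02^{\sigma^*}$. It is \emph{admissible} if it is large or small. On small shapes, TOLL is the protocol of Lemma~\ref{lm:om}.

For the description of the four phases, fix a large shape. Then $m\ge m_0$ and $\tau\ge0.3m$. Put
\[
s=\lfloor m/300\rfloor,\qquad P=\rho+s+3,\qquad
b=\begin{cases}3\rho+1&\text{if }\sigma<\sigma^*,\\ 3\rho+2&\text{if }\sigma=\sigma^*.\end{cases}
\]
Split $R$ into consecutive blocks $V,G_1,\dots,G_\rho,H,S$ with
\[
|G_r|=g,\qquad |H|=h,\qquad |S|=3s+7 .
\]
Then $|V|\ge0.98m$. We also write $G_{\rho+1}=H$. Members of $V$ are \emph{voters}, and members of $G_1,\dots,G_{\rho+1}$ are \emph{reporters}. Let $S^-$ be the first $3(s-D)+1$ members of $S$. Let $Z$ be the last $\Lambda$ members of $R\setminus S$, and let $K$ be the first $\Delta$ members of $Z$. Every $\GC$, guarded run and publication below is carried out by all of $N$.

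After round $P$ the protocol will discard $S$ and $b$ further processors, and recurse on the shape
\begin{equation}\label{eq:succ}
(m,m',\tau'),\qquad m'=m-(3s+7)-b,\qquad \tau'=\tau-P .
\end{equation}

\begin{lemma}\label{lm:shape}
(a) A shape with $1\le\sigma\le7$, $\nu\le m+1$ and $m>\tau+2T$ is admissible. This covers every shape $(m,m,\tau)$ with $1\le\sigma\le7$.
(b) For a large shape, the shape \eqref{eq:succ} is admissible, and $m'\le0.99m$.
\end{lemma}
\begin{proof}
(a) The shape is large if $m\ge m_02^{\sigma^*}$, and otherwise it is large or small. If $\nu=m$, then $\tau$ and $T$ are both less than $m/3$.

(b) We have $\tau'\ge0$ and $0.985m\le m'\le0.99m$, so $m\le1.02m'$. The new slack is $\sigma+3\rho+2-b=\min\{\sigma+1,\sigma^*\}$. If $\sigma<\sigma^*$, the new shape is large because $m'\ge m/2$. If $\sigma=\sigma^*$, it is large unless $m'<m_0$. In that case $\tau'=(m'-\sigma^*)/3<0.3m'$ and $2\lfloor(m-1)/3\rfloor<0.68m'$, so it is small.
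\end{proof}

\subsection{Phase 1: relay one bit to the committee}

This phase occupies rounds $1$ to $\rho+2$.

\emph{1) Vote:} In round 1, each voter sends its input to $G_1$. Member $j\in G_1$ records the value $X_j(p)$ received from each voter $p$, and lets $\kappa_j$ be a most frequent value. It sets $\beta_j=1$ if $\kappa_j$ came from at least $0.55|V|$ voters, and $\beta_j=0$ otherwise.

\emph{2) Relay:} In round $r+1$, for $1\le r\le\rho$, each $p\in G_r$ sends $\beta_p$ to $G_{r+1}$. Member $j\in G_{r+1}$ records the received bits as a vector $Y_j$ and lets $\beta_j$ be their majority.

\emph{3) Deliver:} In round $\rho+2$, each $j\in H$ sends $\beta_j$ to $S$. Each member of $S$ takes the majority as its \emph{committee input}.

\subsection{Phase 2: run the committee and audit the relay}

This phase occupies the next $s+1$ rounds and ends with round $P$. Throughout it, $S$ runs TOLL with shape $(3s+7,3s+7,s)$ on the committee inputs, with $N$ as listeners. Let $x_i$ be the output at member $i$. The following steps run in parallel with this call. Their rounds are counted from the start of the phase.

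\emph{1) Test for unanimous inputs (rounds 1--7):} Run $\GC$ on the inputs $w_i$, and let $a_i$ be the value obtained. Meanwhile the members of $G_1$ exchange their vectors $X_j$. In round 6, each voter $p$ sends all voters a bit, which is $1$ exactly when its grade was $1$ and $w_p=a_p$. Voter $i$ records these bits as a vector $E_i$. It is \emph{convinced} if $E_i$ has at least $0.6|V|$ ones. In round 7, each voter $i$ sends $E_i$ to $G_1$ and tells $N$ whether it is convinced. Member $i$ sets $q_i=1$ if at least $0.6|V|$ voters claim to be convinced, and $q_i=0$ otherwise.

\emph{2) Grade the test (rounds 8--17):} Run $\GC$ on $q_i$, and let $q_i'$ be the value obtained. Run $\GC$ on the bit ``$q_i'=1$ with grade $1$'', and let $q_i''$ be the value obtained. Let $\lambda_i$ be the bit ``$q_i''=1$ with grade $1$''.

\emph{3) Report (rounds 18--23):} Each reporter sends a report to $N$. For each reporter, the members then run $\GC$ on the report received. The value obtained is the member's \emph{copy} of that report.

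The report of $j\notin G_1$ is $Y_j$, which determines $\beta_j$. The report of $j\in G_1$ consists of $\kappa_j$, $\beta_j$ and the following data.
\begin{itemize}
\item For each $j'\in G_1$, a list $J_{jj'}$ of $\Lambda$ distinct voters. It begins with as many voters as possible on which $X_j$ differs from the vector received from $j'$.
\item A family $\mathcal Q_j$ of $\Lambda$ disjoint pairs of voters. Call a pair $\{p,i\}$ \emph{suspect} if $X_j(p)\ne a_j$ and the vector received from $i$ has $E_i(p)=1$. Reporter $j$ builds a maximal family of disjoint suspect pairs. It reports $\Lambda$ of them if there are that many, and arbitrary disjoint pairs otherwise.
\end{itemize}
A report has $O(\ell+\log m)$ bits.

\emph{4) Select a candidate (rounds 24--28):} If $q_i''=1$, let $u_i=a_i$. Otherwise let $u_i$ be a most frequent value $\kappa_j$ in $i$'s copies of the reports of $G_1$. Run $\GC$ on $u_i$, obtaining the \emph{candidate} $c_i$ with grade $\gamma_i$. Member $i$ then sets its \emph{override} $z_i$ by the first rule that applies:
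\begin{enumerate}
\item[(Z1)] If $\gamma_i=0$, then $z_i=0$.
\item[(Z2)] If $q_i''=1$, then $z_i=1$.
\item[(Z3)] If, for some $r\le\rho$, at least $3g/4$ of its copies for $G_r$ have the same bit $\beta_j=v$, then $z_i=v$, using the least such $r$.
\item[(Z4)] Otherwise $z_i=\bot$.
\end{enumerate}

\emph{5) Apply the override (rounds 29 to $s+1$):} For each $v\in\{0,1\}$, in parallel, perform a guarded run with the single committee $S^-$ on the bit ``$z_i=v$''. This takes $5+(s-D+1)=s-27$ rounds. Let $d_i^v$ be the result. Member $i$ sets
\begin{equation}\label{eq:y}
y_i=\begin{cases}1&\text{if }d_i^1=1,\\ 0&\text{if }d_i^1=0\text{ and }d_i^0=1,\\ x_i&\text{otherwise.}\end{cases}
\end{equation}

\begin{remark}
The bit $1$ stands for ``output the candidate'' and the bit $0$ for ``output $0^\ell$''. All recursive calls therefore have one-bit inputs.
\end{remark}

\subsection{Phase 3: choose the processors to discard}

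This phase starts together with Step 5 of Phase 2. It takes $6\Delta+6$ rounds, and so it ends before round $P$.

\emph{1) Form a verdict:} Each member holds the bit $q_i'$ and, for each reporter, the grade of its copy of the report. On each of these bits, in parallel, perform a guarded run whose committees are the $\Delta$ singletons of $K$, and then run $\GC$ on the result. The values obtained form the member's \emph{verdict}. It sets $\ok_i=1$ if all these final grades are $1$, and $\ok_i=0$ otherwise. The verdict bit arising from $q'$ is called the \emph{flag}. A reporter whose verdict bit is $0$ is \emph{exposed}.

\emph{2) List conflicts:} From its verdict, its copies and its value $a=a_i$, a member forms the following subsets of $R\setminus S$, called \emph{conflicts}. In (C2)--(C5), all reporters involved must be unexposed.
\begin{enumerate}
\item[(C1)] $\{j\}$, if $j$ is exposed.
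\item[(C2)] $\{p,j\}$, if $p\in G_r$, $j\in G_{r+1}$ and $Y_j(p)\ne\beta_p$.
\item[(C3)] $\{j,j',p\}$, if $j,j'\in G_1$, $\beta_j=1$, $\beta_{j'}=0$, and $p$ is the first entry of $J_{jj'}$.
\item[(C4)] $\{j,j',p\}$, if $j,j'\in G_1$, $\beta_j=1$, $\kappa_{j'}\ne\kappa_j$, and $p\in J_{jj'}$.
\item[(C5)] $\{j\}\cup Q$, if the flag is $1$, $j\in G_1$, $(\kappa_j,\beta_j)\ne(a,1)$, and $Q\in\mathcal Q_j$.
\end{enumerate}
A \emph{partner} of an unexposed $j\in G_{r+1}$ is a member $p\in G_r$ that is exposed or forms a conflict (C2) with $j$.

\emph{3) Make a plan:} The \emph{plan} consists of a mode and a set $B\subseteq R\setminus S$. If there are $\Delta$ pairwise disjoint conflicts, the mode is \emph{slow}, and $B$ is the union of $\Delta$ such conflicts, padded to size $\Lambda$.

Otherwise the mode is \emph{tight}. Let $B_H$ consist of $H$ and the first $h$ partners of each unexposed $j\in H$ (all of them, if there are fewer). Let $B_G$ be a union of $\rho$ pairwise disjoint conflicts that avoids $B_H$ and has size at most $2\rho+1$. If there is no such union, let $B_G=\emptyset$. Since $|B_H|\le h+h^2=\rho$, the set $B_G\cup B_H$ can be padded to a set $B$ of size $b$.

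The plan is published to the listeners.

\subsection{Phase 4: continue and output}

This phase occupies rounds $P+1$ to $\tau+1$. Given $B$, let $Z_B\subseteq Z$ be the last $|B|$ members of $R\setminus S$. Let $R[B]$ be the list obtained from $R$ by swapping the members of $B\setminus Z_B$ with those of $Z_B\setminus B$. Thus $R\setminus(B\cup S)$ is a prefix of $R[B]$.

Put $\varphi=\tau-(s-D+1)-\Delta$. Fix integers $\tau_1,\dots,\tau_k\ge0$, as equal as possible, with $\sum_j(\tau_j+1)=\varphi+1$. For $|B|=\Lambda$, let $\Slow(B)$ be the guarded run whose committees are the first $k$ consecutive blocks of $R[B]$, of sizes $3\tau_j+1$. Each has size at most $2m/k$. They avoid $B\cup S$, because
\[
\sum_j(3\tau_j+1)=3\tau-3s-3\Delta+3D-2k\le m-(3s+7)-\Lambda .
\]
A run $\Slow(B)$ started in round $P+1$ ends with round $P+\varphi+1+5k=\tau$, by the choice of $\Delta$.

\emph{1) Main track:} In tight mode, the list $R[B]$ runs TOLL with shape \eqref{eq:succ} on the bits $y_i$, with the listeners of the present instance. This call ends with round $P+\tau'+1=\tau+1$. In slow mode, the members run $\Slow(B)$ on the bits $y_i$ and publish the result in round $\tau+1$. Each member follows its own plan, and each listener follows the plan it decoded. Let $o$ be the bit a listener obtains.

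\emph{2) Backup track:} In parallel, the members run $\Slow(Z)$ on the bits $\ok_i$ and, separately, on the bits $y_i$. They publish both results in round $\tau+1$. Let $\omega$ and $\bar o$, respectively, be the bits a listener obtains.

\emph{3) Output:} In round $\tau+1$ the members also publish $\lambda_i$ and $c_i$. Let $\lambda$ and $c$ be the values a listener obtains. The listener sets $\hat o=o$ if $\omega=1$, and $\hat o=\bar o$ otherwise. It outputs $c$ if $\lambda=1$ or $\hat o=1$, and it outputs $0^\ell$ otherwise.

\subsection{Provable performance of TOLL}

By Lemma~\ref{lm:shape}, every recursive call has an admissible shape with fewer active members. Hence TOLL is well defined on all admissible shapes, and the listeners output after $\tau+1$ rounds in every execution.

\begin{lemma}\label{lm:cost}
On an admissible shape, in every execution, the honest members send $O(m^2+m\ell)$ bits in total to members, and $O(m+\ell)$ bits in total to each listener.
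\end{lemma}
\begin{proof}
Honest members may follow different plans, for example inside an unsound committee. We therefore bound each position separately. For a position $i$ of $N$, let $I(i)$ be the largest number of bits its code can send to members, over all inputs and all received messages. Let $L(i)$ be the largest number it can send to one listener. Write $I_{\max},L_{\max}$ for the maxima and $I_\Sigma,L_\Sigma$ for the sums over all positions. For small shapes these are $O(\ell)$. For the moment we ignore message headers.

Consider a large shape, and count the singleton committees as nonrecursive. Outside the recursive calls there are $O(1)$ runs of $\GC$ and publications, on strings of $O(\ell+\log m)$ bits. There are also $O(1)$ exchanges of single bits between members. The inputs, the vectors $X_j$ and $E_i$, and the reports are each sent to or from one of the $O(1)$ reporters. Together these contribute $O(m^2+m\ell)$ to $I_\Sigma$ and $O(m+\ell)$ to $L_\Sigma$. When $\ell=1$, an inactive position has $I(i)=O(m)$ and $L(i)=O(1)$.

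The recursive calls have one-bit inputs, and their shapes do not depend on the execution. There are three calls within $S$, at most $3k$ calls in the runs of $\Slow$, and the call \eqref{eq:succ}. If call $e$ has $m_e$ active members, then
\begin{equation}\label{eq:squares}
\sum_e m_e^2\le\bigl(3\cdot0.011^2+3k(2/k)^2+0.99^2\bigr)m^2\le0.99m^2 .
\end{equation}
Whatever its plan, a member outside $Z$ takes in each call either one fixed position, or an inactive position of \eqref{eq:succ}, or no position. Distinct members have distinct fixed positions. The $\Lambda$ members of $Z$ may take any position.

Only the call \eqref{eq:succ} addresses the listeners. Marking its quantities with a prime,
\[
L_{\max}\le L_{\max}'+O(m+\ell),\qquad L_\Sigma\le L_\Sigma'+\Lambda L_{\max}'+O(m+\ell).
\]
Since $m'\le0.99m$, induction gives $L_{\max}=O(m+\ell)$, and then $L_\Sigma=O(m+\ell)$. Each of the other $O(1)$ calls has $N$ as listeners. By the bounds just proved, its messages to them contribute $O(m^2)$. Hence
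\[
I_{\max}\le\sum_eI_{\max}^e+O(m^2+m\ell),\qquad
I_\Sigma\le\sum_e\bigl(I_\Sigma^e+\Lambda I_{\max}^e\bigr)+O(m^2+m\ell).
\]
By \eqref{eq:squares}, induction gives $I_{\max}=O(m^2+m\ell)$. The terms $\Lambda I_{\max}^e$ then total $O(m^2)$, and a second induction gives $I_\Sigma=O(m^2+m\ell)$.

Finally, to keep parallel calls apart, each instance prefixes an $O(1)$-bit tag to its own messages and to those of its calls. The tags and the round determine the length of a message. The number of messages is at most the number of bits counted above. So the tags added by one instance are absorbed by the additive terms, and the same recurrences hold with headers included.
\end{proof}

\begin{lemma}\label{lm:correct}
On every admissible shape, TOLL satisfies (V) and (A).
\end{lemma}
\begin{proof}
See Section~\ref{sec:analysis}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ba}]
Let $N=R$ consist of the first $3t+1$ processors, let $\tau=t$, and let all $n$ processors listen. The shape is admissible by Lemma~\ref{lm:shape}(a), $N$ is sound, and $f(R)\le\tau$. Lemma~\ref{lm:correct} gives validity and consistency after $t+1$ rounds. Lemma~\ref{lm:cost} bounds the communication by $O(m^2+m\ell+n(m+\ell))=O(n\ell+nt)$.
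\end{proof}

\section{Analysis of the consistency and validity of TOLL}\label{sec:analysis}

We prove Lemma~\ref{lm:correct} by induction on $m$. Small shapes are covered by Lemma~\ref{lm:om}. Throughout this section the shape is large, $N$ is sound, and all recursive calls satisfy (V) and (A). In particular,
\begin{equation}\label{eq:fv}
f(V)<0.34m<0.35|V| .
\end{equation}
By Lemma~\ref{lm:guard} and \eqref{eq:y}, the following hold for $v\in\{0,1\}$ and every honest $i$.
\begin{itemize}
\item[(Y1)] If all honest overrides are $v$, then $y_i=v$.
\item[(Y2)] If all honest overrides lie in $\{v,\bot\}$, then $y_i\in\{v,x_i\}$.
\item[(Y3)] If all honest overrides are $\bot$, then $y_i=x_i$.
\end{itemize}

\subsection{The test for unanimous inputs}

\begin{lemma}\label{lm:test}
\begin{enumerate}
\item[(a)] If some honest member has $q'=1$, then $a$ is common and at least $|V|/4$ honest voters are convinced.
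\item[(b)] If some honest member has $q''=1$, all honest members have $q'=1$.
\item[(c)] If some honest member has $\lambda_i=1$, all honest members have $y=1$.
\item[(d)] If all honest inputs are $w$, every honest member has $\lambda_i=1$ and $c_i=w$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use Lemma~\ref{lm:gc} throughout.

(a) Some honest member has $q=1$, so by \eqref{eq:fv} at least $|V|/4$ honest voters are convinced. By \eqref{eq:fv} again, a convinced honest voter received a $1$ from an honest voter. That voter had grade $1$ in the first $\GC$, so $a$ is common.

(b) Some honest member entered the second $\GC$ of Step 2 with input $1$. That member has $q'=1$ with grade $1$.

(c) All honest members have $q''=1$. By (b) and (a), $u=a$ is common, so all have $\gamma=1$. Thus all have $z=1$ by (Z2), and (Y1) applies.

(d) All honest members have $a=w$ with grade $1$. By \eqref{eq:fv}, all honest voters are convinced and all honest members have $q=1$. Hence $q'=q''=\lambda_i=1$ and $u_i=c_i=w$.
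\end{proof}

\subsection{Conflicts}

Say that the verdict is \emph{confirmed} if some honest member has $\ok_i=1$. In that case the verdict is common, by Lemma~\ref{lm:gc}(b). Moreover, by Lemmas~\ref{lm:gc} and~\ref{lm:guard}, each verdict bit is the input of an honest member to the corresponding guarded run. This has three consequences.
\begin{itemize}
\item The report of an unexposed reporter had grade $1$ at some honest member, so its copy is common. When we write $\beta_j$, $\kappa_j$ or $Y_j$ for an unexposed $j$, we mean this copy.
\item An honest reporter is unexposed, and the common copy is its true report.
\item If the flag is $1$, the conclusions of Lemma~\ref{lm:test}(a) hold. If some honest member has $q''=1$, the flag is $1$, by Lemma~\ref{lm:test}(b).
\end{itemize}
It follows that the conflicts and the plan are common, and that every honest listener decodes this plan. We will also use the following observation.
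\begin{itemize}
\item[(O)] If $r\ge1$ and two unexposed $j,j'\in G_{r+1}$ have $\beta_j\ne\beta_{j'}$, then one of them has a partner.
\end{itemize}
Indeed, $Y_j(p)\ne Y_{j'}(p)$ for some $p\in G_r$. Either $p$ is exposed, or $\beta_p$ differs from one of these two bits.

\begin{lemma}\label{lm:conflict}
If the verdict is confirmed, every conflict contains a dishonest processor. In particular, all partners of an honest reporter are dishonest.
\end{lemma}
\begin{proof}
Suppose that a conflict consists of honest processors. Types (C1) and (C2) are impossible, because honest reporters are unexposed and report what they sent and received.

In type (C3), $X_j\ne X_{j'}$, so the first entry $p$ of $J_{jj'}$ sent different values to $j$ and $j'$. In type (C4), $j$ received $\kappa_j$ from at least $0.55|V|$ voters. Since $\kappa_{j'}\ne\kappa_j$, reporter $j'$ received it from at most $|V|/2$ voters. So $X_j$ and $X_{j'}$ differ on at least $0.05|V|\ge\Lambda$ voters, and every entry of $J_{jj'}$ sent different values to $j$ and $j'$. In both types $p$ is dishonest, a contradiction.

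In type (C5), $a$ is common and at least $|V|/4$ honest voters are convinced. Since $(\kappa_j,\beta_j)\ne(a,1)$, reporter $j$ received $a$ from fewer than $0.55|V|$ voters. So for each convinced honest voter $i$, more than $0.05|V|$ voters $p$ satisfy $E_i(p)=1$ and $X_j(p)\ne a$. As $0.05|V|>2\Lambda$, any family of fewer than $\Lambda$ disjoint suspect pairs can be extended. Thus all pairs in $\mathcal Q_j$ are suspect. But if $p$ and $i$ are honest, $E_i(p)=1$ implies $X_j(p)=w_p=a$. So a pair of honest voters is never suspect, a contradiction.
\end{proof}

\subsection{Overrides}

\begin{lemma}\label{lm:override}
Suppose that the verdict is confirmed and the mode is tight.
\begin{enumerate}
\item[(a)] If an honest member has override $v\in\{0,1\}$, then at least $2g/3$ unexposed members $j$ of $G_\rho$ have $\beta_j=v$. In particular, $0$ and $1$ are not both honest overrides.
\item[(b)] If an honest member has override $\bot$, then $f(B_G)\ge\rho$.
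\end{enumerate}
\end{lemma}
\begin{proof}
Let $U$ be the union of a maximal family of disjoint conflicts. Then $U$ meets every conflict, and $|U|<\Lambda$ because the mode is tight. Call a reporter \emph{clean} if it is outside $U$. Clean reporters are unexposed by (C1), and each of $G_1,\dots,G_\rho$ has more than $g-\Lambda\ge2g/3$ of them. Each list $J_{jj'}$ has an entry outside $U$, and each family $\mathcal Q_j$ has a pair disjoint from $U$. Hence (C4) and (C5) give the following.
\begin{enumerate}
\item[(i)] If a clean $j\in G_1$ has $\beta_j=1$, all clean $j'\in G_1$ have $\kappa_{j'}=\kappa_j$.
\item[(ii)] If an honest member has $q''=1$, all clean $j\in G_1$ have $(\kappa_j,\beta_j)=(a,1)$.
\end{enumerate}

(a) We first find an $r\le\rho$ such that at least $2g/3$ clean members of $G_r$ have bit $v$. If the override came from (Z3), the group used there will do, since $3g/4-\Lambda\ge2g/3$. If it came from (Z2), take $r=1$ by (ii).

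Suppose it came from (Z1), so that $v=0$, and suppose that a clean $j\in G_1$ has $\beta_j=1$. By (i), every honest member with $q''=0$ has $u=\kappa_j$. By (ii), so does every honest member with $q''=1$. Then all honest members have $\gamma=1$, a contradiction. So all clean members of $G_1$ have bit $0$, and we take $r=1$.

If $r<\rho$, every clean $j\in G_{r+1}$ has $Y_j(p)=\beta_p$ for all clean $p\in G_r$, by (C2). Hence $\beta_j=v$. Repeating this argument proves the statement for $G_\rho$.

(b) Rule (Z3) did not apply at that member. So each of $G_1,\dots,G_\rho$ contains more than $g/4-\Lambda>h^2$ unexposed reporters with each bit. For $r=\rho-1,\dots,1$, in this order, we choose a conflict of size at most two inside $G_r\cup G_{r+1}$, disjoint from $B_H$ and from the conflicts already chosen.

At step $r$, these sets occupy at most $h^2$ members of $G_{r+1}$ and no member of $G_r$. Pick two unoccupied, unexposed members of $G_{r+1}$ with different bits. By (O), one of them, say $j$, has a partner $p\in G_r$. Choose $\{p\}$ if $p$ is exposed, and $\{p,j\}$ otherwise.

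At the end only one member of $G_1$ is occupied. Two other unexposed members of $G_1$ with different bits give a conflict (C3). We have found $\rho$ disjoint conflicts that avoid $B_H$ and have total size at most $2(\rho-1)+3=2\rho+1$. So $B_G$ is a union of $\rho$ disjoint conflicts, and Lemma~\ref{lm:conflict} applies.
\end{proof}

\subsection{One dishonest processor for each round}

The next lemma is the central step of the analysis.

\begin{lemma}\label{lm:pay}
Suppose that $y$ is not common. Then $f(S)\ge s-D+1$. If in addition the verdict is confirmed and the mode is tight, then $f(B\cup S)\ge P$.
\end{lemma}
\begin{proof}
If $f(S)\le s-D$, then $S$ and $S^-$ are sound. In that case $x$ is common by (A), and $d^0,d^1$ are common by Lemma~\ref{lm:guard}. So $y$ is common. This proves the first statement.

For the second, Lemma~\ref{lm:override}(a) shows that the honest overrides lie in $\{v,\bot\}$ for some bit $v$. By (Y1) one of them is $\bot$, so $f(B_G)\ge\rho$ by Lemma~\ref{lm:override}(b). The sets $B_G$, $B_H$ and $S$ are disjoint, so it remains to prove
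\begin{equation}\label{eq:goal}
f(S)+f(B_H)\ge s+3 .
\end{equation}
We may assume $f(S)\le s+2$. Then $S$ is sound, since $|S|=3s+7$, and (V) applies to the call that produces $x$.

\emph{Case 1: some honest override is $v$.} If all honest committee inputs were $v$, then $x_i=v$ at all honest members, and $y$ would be common by (Y2). So some honest member of $S$ has committee input $1-v$. It received $1-v$ from at least $35$ of the $69$ members of $H$.

If all honest members of $H$ have bit $v$, these $35$ senders are dishonest. Otherwise some honest $j\in H$ has $\beta_j=1-v$, so more than $g/2$ entries of $Y_j$ equal $1-v$. By Lemma~\ref{lm:override}(a), $j$ has more than $g/6\ge h$ partners. Then $B_H$ contains $h$ of them, and they are dishonest by Lemma~\ref{lm:conflict}. Either way $f(B_H)\ge35=D+2$. Together with $f(S)\ge s-D+1$, this gives \eqref{eq:goal}.

\emph{Case 2: all honest overrides are $\bot$.} By (Y3), $x$ is not common. Hence $f(S)\ge s+1$ by (A), and two honest members of $S$ have different committee inputs by (V). In particular $f(H)\ge1$.

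If $f(H)=1$, the honest members of $H$ do not all have the same bit, since that bit would be the majority at every member of $S$. By (O), an honest member of $H$ then has a partner. So $B_H$ contains a dishonest member of $G_\rho$. Thus $f(B_H)\ge2$ whether $f(H)=1$ or $f(H)\ge2$, and \eqref{eq:goal} follows.
\end{proof}

\subsection{The two tracks}

\begin{lemma}\label{lm:tracks}
If $f(R)\le\tau$, then $\hat o$ is common. If moreover all honest members have $y=v$, then $\hat o=v$.
\end{lemma}
\begin{proof}
The set $R$ is sound because $m>3\tau$. If an honest listener has $\omega=1$, then some honest member has $\ok_i=1$, by Lemma~\ref{lm:guard}. So whenever an honest listener uses $o$, the verdict is confirmed, and all honest members and listeners follow the same plan.

Suppose that all honest members have $y=v$. Then $\bar o=v$ by Lemma~\ref{lm:guard}. If the verdict is confirmed, then also $o=v$, by Lemma~\ref{lm:guard} in slow mode and by (V) in tight mode. So $\hat o=v$ at every honest listener.

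Now suppose that $y$ is not common. Then $f(S)\ge s-D+1$ by Lemma~\ref{lm:pay}. For any set $B'\subseteq R\setminus S$ of size $\Lambda$, we have
\begin{equation}\label{eq:slow}
f(B')\ge\Delta\quad\Longrightarrow\quad\text{the result of }\Slow(B')\text{ is common.}
\end{equation}
Indeed, its committees are disjoint and together contain at most $\varphi<\sum_j(\tau_j+1)$ dishonest processors. So one of them is sound, and Lemma~\ref{lm:guard} applies.

If $K$ has an honest member, the guarded runs of Phase 3 have common results. Then all honest members have $\ok_i=1$, and all honest listeners have $\omega=1$. If $K$ has no honest member, then $f(Z)\ge\Delta$, and both $\omega$ and $\bar o$ are common by \eqref{eq:slow}. Thus $\omega$ is always common, and if $\omega=0$ then $\hat o=\bar o$ is common.

Let $\omega=1$, so that the verdict is confirmed. In slow mode, $f(B)\ge\Delta$ by Lemma~\ref{lm:conflict}, and $o$ is common by \eqref{eq:slow}. In tight mode, Lemma~\ref{lm:pay} gives $f(R\setminus(B\cup S))\le\tau-P=\tau'$. The call \eqref{eq:succ} then has a sound member list and at most $\tau'$ dishonest active members. So $o$ is common by (A).
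\end{proof}

\subsection{Proof of Lemma~\ref{lm:correct}}

If all honest inputs are $w$, Lemma~\ref{lm:test}(d) shows that every honest listener obtains $\lambda=1$ and $c=w$. It therefore outputs $w$, which proves (V).

For (A), let $f(R)\le\tau$. By Lemma~\ref{lm:tracks}, $\hat o$ is common. If some honest listener has $\lambda=1$, then some honest member has $\lambda_i=1$, and so $\hat o=1$ by Lemmas~\ref{lm:test}(c) and~\ref{lm:tracks}. Hence, if $\hat o=0$, all honest listeners output $0^\ell$.

If $\hat o=1$, every honest listener outputs $c$. By Lemma~\ref{lm:tracks} and (Y1), not all honest overrides are $0$. By (Z1), some honest member therefore has $\gamma_i=1$. So the candidate is common, and all honest listeners decode the same $c$. This proves (A) and completes the induction. \hfill$\square$

\section{The extension of TOLL to the Byzantine broadcast problem}\label{sec:bb}

Running BA after the leader's round would take $t+2$ rounds. The distinction between members and active members saves the extra round.

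\begin{proof}[Proof of Theorem~\ref{thm:bb}]
For $t=0$ the leader sends its value to everyone. Let $t\ge1$. Let $R$ consist of $3t$ processors other than the leader, and let $N$ be $R$ followed by the leader. In round 1 the leader sends its value to $N$. In the next $t$ rounds, $N$ runs TOLL with shape $(3t+1,3t,t-1)$ on the received values, with all $n$ processors as listeners. Here $\sigma=3$, $T=t$ and $3t>(t-1)+2t$, so the shape is admissible by Lemma~\ref{lm:shape}(a).

The list $N$ is sound. If the leader is honest, (V) shows that all honest processors output its value. Otherwise $f(R)\le t-1$, and (A) gives consistency. By Lemma~\ref{lm:cost}, the communication is $O(n\ell+nt)$ bits.
\end{proof}

\section{Conclusion}\label{sec:concl}

Error-free Byzantine agreement and broadcast on $\ell$-bit values can be solved with $n\ge3t+1$ processors, $t+1$ rounds and $O(n\ell+nt)$ bits. Thus exact round optimality costs only a constant factor in communication over the best protocols with $O(t)$ rounds. Two questions remain. The first is to obtain a moderate constant; ours is dominated by the exponential protocol used on small shapes. The second is whether the same communication suffices to stop within $\min\{f+2,t+1\}$ rounds when only $f$ processors are dishonest, as \cite{AD} does at polynomial cost.

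\end{document}
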